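\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pq}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\bigl\langle #1\bigr\rangle}

\begin{document}
\title{Mixing rates for undamped stochastic viscous conservation laws\\ on the whole line}
\author{Claude}
\date{Autonomous unpublished manuscript}
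\maketitle

\begin{abstract}
We study how fast a randomly forced viscous conservation law on the real line forgets its initial condition when there is no damping. The flux is uniformly convex with bounded second derivative, the viscosity is any positive number, and the force is white in time and smooth in space. We treat two settings. (a) If the force is integrable in space and the flux has its minimum at zero, solutions with integrable data converge locally to one stationary solution at an exponential rate. One Brownian motion with an arbitrary nonzero profile is enough. (b) If the force is spatially homogeneous, then for every mean velocity the convergence rate is at least $t^{-1/3+o(1)}$. For unimodal covariances, the exponent $1/3$ is exact for almost every mean, and for every mean in the case of the Burgers equation. The proofs use a two-sided substitute for the Cole--Hopf formula and a Gaussian integration by parts along spatial translations.
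\end{abstract}

\tableofcontents

\section{Introduction}

A scalar conservation law with viscosity and a random force is among the simplest equations in which transport, dissipation and noise reach a statistical balance. This paper concerns the equation
\begin{equation}\label{eq:cl}
u_t+F(u)_x=\nu u_{xx}+\partial_x\dot W,\qquad x\in\R,\quad \nu>0,
\end{equation}
where $W(t,x)$ is Brownian in $t$ and smooth in $x$. The choice $F(u)=u^2/2$ gives the stochastic Burgers equation. We ask at what rate solutions approach a stationary state.

If $u=h_x$, the height $h$ solves the Hamilton--Jacobi equation
\begin{equation}\label{eq:hj}
h_t+F(h_x)=\nu h_{xx}+\dot W.
\end{equation}
On a circle, each mean velocity carries one stationary solution, and exponential convergence to it is known in many cases; see \cite{Sin91,EKMS00,GIKP05,Bor18}. On the line the heat operator has no spectral gap. The usual remedy is to add a damping term $au$ with $a>0$. With damping, Nersesyan and Zhao \cite{NZ24} proved exponential mixing for the complex Ginzburg--Landau equation. Gao \cite{Gao26} and Gao and Li \cite{GL26} proved polynomial mixing for viscous and hyperviscous conservation laws, when sufficiently many modes are forced. Gao and Li point out that their method cannot dispense with the damping, and they distinguish two kinds of forcing for the undamped problem.

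The first kind decays in space. For the Burgers equation, stationary solutions were studied in \cite{HK03,BK10,Bak13}. As noted in \cite{GL26}, a rate was known only in the setting of \cite{BK10}, where the potential is assumed to form a deep trap.

The second kind is spatially homogeneous. For the Burgers equation, existence, uniqueness and attraction were established in various settings in \cite{BCK14,Bak16,BL19,DGR21,Li26}. For other fluxes, with kick forcing, \cite{DDG23} gives invariant measures for an unbounded set of means. These results are qualitative, and we know of no rate of convergence, even for the Burgers equation. The model is conjectured to belong to the Kardar--Parisi--Zhang (KPZ) class \cite{BK18}. Heights should then fluctuate by $t^{1/3}$ over distances $t^{2/3}$, so velocities should relax like $t^{-1/3}$. KPZ exponents have been proved, for instance, for the exclusion process \cite{BS10}, for space-time white noise \cite{BQS11,GK22} and for interacting diffusions in equilibrium \cite{LNS20}. These proofs start from an explicit invariant measure, and none is available for \eqref{eq:cl}.

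We obtain mixing rates without damping for both kinds of forcing and for general convex fluxes. The rate is exponential in the first case and $t^{-1/3+o(1)}$ in the second.

Both proofs follow the backward diffusion with drift $-F'(u)$, which is the generalized polymer of \cite{GIKP05,BK18}. Although there is no Cole--Hopf formula, the difference of two heights lies between two exponential moments of this diffusion (Lemma~\ref{lem:ch}). For a decaying force we show that the noise, however weak, pins the diffusion near the origin. This is the analogue, for a general flux, of localization for copolymers and disordered pinning models \cite{BdH97,GT06}.

For a homogeneous force we trap a solution between two solutions whose means differ by $t^{-1/3+o(1)}$, in the spirit of the comparison argument of Cator and Pimentel \cite{CP15}. The curvature needed for this comes from the shear argument of Bakhtin and Dow \cite{BD23}. The fluctuation bound comes from playing the variance of the height against the displacement of the diffusion, as in \cite{BS10,BQS11}. In place of an explicit invariant measure we use an integration by parts formula (Lemma~\ref{lem:ibp}), which is related to the use of Stein's method for the white-noise KPZ equation by Gu and Quastel \cite{GQ24}.

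Section~\ref{sec:main} states the assumptions and the results. Section~\ref{sec:comp} sets up the comparison method. Sections~\ref{sec:dec} and~\ref{sec:hom} contain the estimates for the two kinds of forcing, and Section~\ref{sec:proof} proves the theorems. The appendix records the Gaussian inequalities that we use and the passage from periodic noise to the line.

\subsection*{Notation}
The letters $c,C$ denote positive constants whose values may change. We write $\PP,\EE$ for the law of the noise and $\|\cdot\|_p$ for the norm of $L^p(\PP)$. Norms in the space variable are written $\|\cdot\|_{L^p}$. For a fixed realization of the noise, $\Pq$ and $\av{\cdot}$ denote probability and expectation over the backward diffusions.

\section{Main results}\label{sec:main}

Throughout, $\nu>0$ is arbitrary, the noise is defined for all $t\in\R$, and
\begin{equation}\label{H1}\tag{H1}
F\in C^\infty(\R),\qquad 0<c_0\le F''\le c_1<\infty .
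\end{equation}
We normalize $F(0)=0$. In the \emph{decaying} setting we assume
\begin{equation}\label{H2}\tag{H2}
W(t,x)=\sum_{j\ge1}\beta_j(t)\int_{-\infty}^xg_j(y)\,dy,\qquad
0\ne g=(g_j)\in\bigcap_{k\ge0}W^{k,1}(\R;\ell^2),\qquad F'(0)=0,
\end{equation}
where the $\beta_j$ are independent Brownian motions. The force is then $\sum_jg_j\dot\beta_j$. In the \emph{homogeneous} setting we assume
\begin{equation}\label{H3}\tag{H3}
W(t,x)=\int_0^t\!\!\int_\R\phi(x-y)\,\xi(ds,dy),\qquad 0\neq\phi\in C_c^\infty(\R),
\end{equation}
where $\xi$ is space-time white noise. We put $R(x)=\int\phi(x+y)\phi(y)\,dy$ and fix $r_0$ with $\operatorname{supp}R\subset[-r_0,r_0]$. Under \eqref{H3}, the equation is well posed in the space $\mathcal X$ of continuous functions that are $O(|x|^\delta)$ at infinity for every $\delta>0$; see Proposition~\ref{prop:line}.

\begin{theorem}[Decaying force]\label{thm:dec}
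Assume \eqref{H1} and \eqref{H2}. There is an adapted, time-stationary process $U$ with values in $L^2_{\rm loc}(\R)$ that solves \eqref{eq:cl} in the sense of distributions, and there are $c,C>0$, with the following property. For every $\rho>0$ and $u_0\in L^1\cap L^\infty$, the solution with $u(0)=u_0$ satisfies
\begin{equation}\label{eq:dec}
\EE\|u(t)-U(t)\|_{L^1(-\rho,\rho)}\le C_\rho\bigl(1+\|u_0\|_{L^1}\bigr)e^{-ct},\qquad t\ge C\|u_0\|_{L^1}.
\end{equation}
\end{theorem}

\begin{theorem}[Homogeneous force]\label{thm:hom}
Assume \eqref{H1} and \eqref{H3}. For every $\theta\in\R$ there is an adapted, space-time stationary solution $U^\theta$ of \eqref{eq:cl} with mean $\theta$. Its law $\mu_\theta$ at a fixed time is the only invariant measure on $\mathcal X$ that is stationary and ergodic under translations and has mean $\theta$. Moreover:
\begin{enumerate}
\item[(a)] Let $u_0$ be continuous and suppose that, for some $K$,
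\begin{equation}\label{eq:data}
|u_0|\le K,\qquad \Bigl|\int_y^{y'}(u_0-\theta)\Bigr|\le K\bigl(1+|y'-y|^{1/2}\bigr)\quad\text{for all }y,y'.
\end{equation}
Then for every $\eps>0$,
\begin{equation}\label{eq:hom}
\sup_{x\in\R}\EE|u(t,x)-U^\theta(t,x)|\le C_{\eps,K,\theta}\,t^{-1/3+\eps},\qquad t\ge1 .
\end{equation}
\item[(b)] Suppose that $R'\le0$ on $(0,\infty)$. For Lebesgue almost every $\theta$, and for every $\theta$ if $F(u)=u^2/2$, the solution with $u_0\equiv\theta$ satisfies
\[
\lim_{t\to\infty}\frac{\log\EE|u(t,0)-U^\theta(t,0)|}{\log t}=-\frac13 .
\]
\end{enumerate}
\end{theorem}

Condition \eqref{eq:data} holds for continuous periodic data of mean $\theta$, and for bounded continuous data in $\theta+L^2(\R)$. The two theorems give mixing in law at once.

\begin{corollary}
Let $\Phi$ be a Lipschitz function on $L^1(-\rho,\rho)$. Then $|\EE\Phi(u(t))-\EE\Phi(U(0))|=O(e^{-ct})$ in the setting of Theorem~\ref{thm:dec}, and $|\EE\Phi(u(t))-\int\Phi\,d\mu_\theta|=O(t^{-1/3+\eps})$ in the setting of Theorem~\ref{thm:hom}(a). In particular, this holds for the undamped stochastic Burgers equation.
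\end{corollary}

\begin{remark}
In Theorem~\ref{thm:dec} it is the nonlinearity that replaces the damping. If $F=0$ and $\int g\neq0$, the variance of $u(t,0)$ grows like $\log t$. The convergence has to be local, because the integral of the difference of two solutions is conserved.
\end{remark}

\begin{remark}
Theorem~\ref{thm:dec} needs neither damping nor a lower bound on the number of forced modes. It does not contain the results of \cite{GL26}, which allow non-convex fluxes, hyperviscosity, a deterministic force, and rougher and more slowly decaying noise. We do not treat those cases. In Theorem~\ref{thm:hom} we do not remove the factor $t^\eps$, and we do not know whether exceptional values of $\theta$ occur in (b).
\end{remark}

\section{Comparison method}\label{sec:comp}

\subsection{Well-posedness for bounded noise}

In this section $W(t,x)=(\sigma(x),B(t))$, where $B$ is a cylindrical Wiener process on a Hilbert space and $\sigma$ is bounded. We assume that on bounded time intervals $W$ and all its $x$-derivatives are bounded, and H\"older continuous in time. This covers \eqref{H2} and the periodic version of \eqref{H3} used below.

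Put $\tilde W=W(t)-W(s)$. Then $h$ solves \eqref{eq:hj} for $t>s$ if and only if $k=h-\tilde W$ solves
\begin{equation}\label{eq:k}
k_t+F(k_x+\tilde W_x)=\nu k_{xx}+\nu\tilde W_{xx}.
\end{equation}
Differentiate in $x$ and apply the maximum principle. If $\ell\ge1$ bounds the first three $x$-derivatives of $\tilde W$ up to time $t$, we get
\begin{equation}\label{eq:gron}
\|u(t)\|_{L^\infty}\le\bigl(\|u(s)\|_{L^\infty}+3\ell\bigr)e^{C\ell(t-s)} .
\end{equation}
By the classical theory \cite{LSU68}, for each Lipschitz $f$ there is a unique spatially Lipschitz solution $h(t)=S_{s,t}f$ with $h(s)=f$, and $k$ is classical for $t>s$. The map $S_{s,t}$ commutes with the addition of constants, and
\begin{equation}\label{eq:mono}
f\le\tilde f\ \Rightarrow\ S_{s,t}f\le S_{s,t}\tilde f,\qquad
f'\le\tilde f'\ \Rightarrow\ (S_{s,t}f)'\le(S_{s,t}\tilde f)' .
\end{equation}
We write $h^\theta_s(t,\cdot)$ for the solution with $f(y)=\theta y$, and $u^\theta_s=\partial_xh^\theta_s$. The index $s$ is omitted when $s=0$, and $S=S_{0,t}$.

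\subsection{A substitute for the Cole--Hopf formula}

The \emph{backward diffusion} of a solution $h$ on $[s,t]$, started from $x$, solves
\[
dX_r^x=-F'\bigl(u(t-r,X^x_r)\bigr)\,dr+\sqrt{2\nu}\,db_r,\qquad X^x_0=x,\qquad 0\le r\le t-s .
\]
Here $b$ is a Brownian motion independent of the noise. The endpoint is $Y^x=X^x_{t-s}$. Put $\alpha_0=c_0/2\nu$ and $\alpha_1=c_1/2\nu$.

\begin{lemma}\label{lem:ch}
Let $h=S_{s,\cdot}f$. Let $\tilde h$ solve \eqref{eq:hj} with Lipschitz data $\tilde f$ and an additional bounded smooth source $q(t,x)$. With $X$ the backward diffusion of $h$, set $Z=(\tilde f-f)(Y^x)+\int_0^{t-s}q(t-r,X^x_r)\,dr$. Then
\begin{equation}\label{eq:ch}
-\frac1{\alpha_1}\log\av{e^{-\alpha_1Z}}\le(\tilde h-h)(t,x)\le-\frac1{\alpha_0}\log\av{e^{-\alpha_0Z}}\le\av Z .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal L=\partial_t+F'(u)\partial_x-\nu\partial_{xx}$ and $d=\tilde h-h$. The noise cancels, and Taylor's formula gives $\mathcal Ld+\gamma d_x^2=q$ with $c_0/2\le\gamma\le c_1/2$. Thus $\psi=e^{-\alpha d}$ satisfies
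\[
\mathcal L\psi+\alpha q\psi=\alpha(\gamma-\nu\alpha)d_x^2\,\psi .
\]
The right side is nonnegative for $\alpha=\alpha_0$ and nonpositive for $\alpha=\alpha_1$. The drift is bounded and $d$ grows at most linearly, so the Feynman--Kac formula gives the first two inequalities. The last one is Jensen's inequality.
\end{proof}

If $Z$ is bounded, \eqref{eq:ch} and Hoeffding's lemma give
\begin{equation}\label{eq:lin}
\bigl|(\tilde h-h)(t,x)-\av Z\bigr|\le\tfrac12\alpha_1\sup|Z|^2 .
\end{equation}
Apply this to Cameron--Martin shifts of $B$, first smooth ones and then all by density. We find that $h(t,x)$ is a Lipschitz function of the noise with constant $C\sqrt{t-s}$. Its Malliavin derivative is
\begin{equation}\label{eq:D}
D_{t-r}h(t,x)=\av{\sigma(X^x_r)},\qquad 0\le r\le t-s .
\end{equation}
The same Lipschitz constant serves for finite infima and suprema of $h(t,\cdot)$. All these variables therefore satisfy the concentration inequality \eqref{eq:conc}.

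\subsection{Meeting of two diffusions}

For $z<x$, take $X^z$ and $X^x$ to be independent under $\Pq$. Let $\tau$ be their first meeting time, and let $\Pi(z,x)$ be the probability that they never meet. After $\tau$ the two paths are exchangeable. Hence
\begin{equation}\label{eq:tv}
\Pi(z,x)=\av{\sgn(Y^x-Y^z)}\le\sup_{|k|\le1}\bigl|\av{k(Y^x)}-\av{k(Y^z)}\bigr| ,
\end{equation}
where the supremum may be restricted to Lipschitz functions $k$.

\begin{lemma}\label{lem:sync}
Let $u,\tilde u$ be the solutions with Lipschitz initial heights $f,\tilde f$, where $\tilde f'-f'\in L^1$. Let $\Pi_a$ refer to the initial height $f+a(\tilde f-f)$. Then
\[
\|u(t)-\tilde u(t)\|_{L^1(z,x)}\le\|\tilde f'-f'\|_{L^1}\int_0^1\Pi_a(z,x)\,da .
\]
\end{lemma}

\begin{proof}
Put $k=\tilde f-f$, and let $Y_a$ be the endpoint for the height $f+ak$. By \eqref{eq:lin},
\[
(\tilde h-h)(t,y)=\int_0^1\av{k(Y_a^y)}\,da=k(-\infty)+\int_0^1\!\!\int_\R k'(w)\,\Pq(Y_a^y>w)\,dw\,da .
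\]
Couple two diffusions after they meet. This shows that $y\mapsto\Pq(Y^y_a>w)$ is nondecreasing, and that it increases by at most $\Pi_a(z,x)$ on $[z,x]$. Now take the total variation in $y$.
\end{proof}

\section{Estimates for a decaying force}\label{sec:dec}

Assume \eqref{H1} and \eqref{H2}, so that $c_0u^2/2\le F(u)\le c_1u^2/2$. The maximum principle for \eqref{eq:k} shows that $\|h^0(t)\|_{L^\infty}$ has finite moments. It\^o's formula gives
\begin{equation}\label{eq:en}
\EE\|u^0(t)\|_{L^2}^2\le Ct,\qquad \EE\|u^0(t)\|_{L^4}^4\le Ct^2 .
\end{equation}
The function $k=h^0-W$ solves the linear equation
\begin{equation}\label{eq:klin}
k_t+\mathfrak b k_x-\nu k_{xx}=\nu W_{xx}-F(W_x),\qquad k(0)=0,
\end{equation}
where $\mathfrak b$ is a bounded difference quotient of $F$. The source tends to zero as $|x|\to\infty$, and so does $k$. Also $\EE\|W(T)\|_{L^\infty}\le\EE\|W_x(T)\|_{L^1}\le C\sqrt T$. Hence, for every $T\ge1$ and all $L\ge L(T)$,
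\begin{equation}\label{eq:far}
\EE\Bigl(-\inf_{|x|\ge L}h^0(T,x)\Bigr)_+\le C\sqrt T .
\end{equation}
Differentiating \eqref{eq:klin} and using the $L^1$-contraction for $k_x$, we also obtain
\begin{equation}\label{eq:L1}
\sup_{t\le1}\EE\|u^0(t)\|_{L^1}^2<\infty .
\end{equation}

\subsection{The growth rate}

Let $\chi\in C_c^\infty$. Test \eqref{eq:hj} against $\chi^2$ and apply Young's inequality. For every solution,
\begin{equation}\label{eq:chi}
\Bigl[\int\chi^2(h-W)\,dx\Bigr]_s^t\le-\frac{c_0}4\int_s^t\!\!\int\chi^2u^2+\frac{4\nu^2}{c_0}(t-s)\int\chi'^2 .
\end{equation}

\begin{lemma}\label{lem:growth}
Let $m(t)=\inf_xh^0(t,x)$. There is $\lambda>0$ such that $\EE m(t)/t\to-\lambda$, and $\EE h^0(t,x)/t\to-\lambda$ for each $x$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the height decreases.} Choose a bounded interval $I$ and $\psi\in C_c^\infty(I)$ with $\int\psi g\ne0$. Then $M(r)=\int\psi\,W_x(r)\,dx$ is a nondegenerate Brownian motion. Put $E=\int_t^{t+1}\!\int_I(u^0)^2$. Testing \eqref{eq:cl} against $\psi$ gives, for $r,r'\in[t,t+1]$,
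\[
|M(r')-M(r)|\le\Bigl|\int\psi u^0(r)\Bigr|+\Bigl|\int\psi u^0(r')\Bigr|+C(E+\sqrt E).
\]
Integrate over $r,r'$ and take expectations. This yields $\EE E\ge c_*>0$, with $c_*$ independent of $t$.

Choose $\chi=1$ on $I$ with $\int\chi'^2$ small enough, and set $a(t)=\int\chi^2h^0(t)/\int\chi^2$. By \eqref{eq:chi} there is $\lambda_*>0$ such that
\begin{equation}\label{eq:a}
\EE a(t+1)\le\EE a(t)-\lambda_*,\qquad \EE a(t)\le\EE a(s)+C(t-s)\quad(s\le t).
\end{equation}
By \eqref{eq:mono}, $\EE m(t)$ is superadditive. So $\EE m(t)/t$ has a finite limit $-\lambda$, and $\lambda\ge\lambda_*$ because $m\le a$.

\textbf{Step 2: the minimum is nearly attained close to the origin.} By \eqref{eq:en},
\begin{equation}\label{eq:osc}
\EE\sup_{|x|\le\rho}|h^0(t,x)-a(t)|\le C_\rho\sqrt t .
\end{equation}
Put $e_j=-\inf_{|x|\ge L}h^0_{(j-1)T}(jT,x)$ and $m_L(t)=\min_{|x|\le L}h^0(t,x)$. By \eqref{eq:far} we can fix an integer $T$ and then $L$ so that $\EE e_j\le\lambda_*T$. By \eqref{eq:mono},
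\[
m(jT)\ge\min\bigl\{m_L(jT),\ m((j-1)T)-e_j\bigr\}.
\]
Iterating this inequality gives
\[
m(nT)\ge\min_{0\le j\le n}\bigl[m_L(jT)-e_{j+1}-\dots-e_n\bigr].
\]
By \eqref{eq:a} and \eqref{eq:osc}, each bracket has mean at least $\EE a(nT)-C\sqrt n$. Each is a Lipschitz function of the noise with constant $C\sqrt n$. So \eqref{eq:conc} gives $\EE m(nT)\ge\EE a(nT)-C\sqrt{n\log n}$ for $n\ge2$. With \eqref{eq:a} and $m\le a$, this shows that $\EE a(t)/t\to-\lambda$. Now use \eqref{eq:osc}.
\end{proof}

\subsection{Recurrence and meeting}

\begin{proposition}\label{prop:meet}
There are $\eps,c>0$ such that, for all $\rho,t>0$ and all deterministic Lipschitz $f$ with $\|f\|_{L^\infty}\le\eps t$, the backward diffusions of $S_{0,\cdot}f$ on $[0,t]$ satisfy
\[
\EE\,\Pi(-\rho,\rho)\le C_\rho e^{-ct}.
\]
\end{proposition}

\begin{proof}
We may assume that $t$ is large. Call an event \emph{likely} if its complement has probability at most $C_\rho e^{-ct}$. Put $\eps=\lambda/500$ and $h=S_{0,\cdot}f$.

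Let $T\ge1$, $s\in[1,2]$ and $n=\lfloor(t-2)/T\rfloor$, so that $nT\ge t/2$. Put $t_j=s+jT$, and define for $1\le j\le n$
\[
k_j=h^0_{t_{j-1}}(t_j,\cdot),\qquad m_j=\inf k_j,\qquad d_j=\inf_{|x|\ge L}k_j-m_j\ge0 .
\]
These objects are independent and identically distributed in $j$. By Lemma~\ref{lem:growth}, \eqref{eq:conc} and \eqref{eq:far}, we can fix $T$ and then $L$ so that
\[
\EE m_1\ge-(\lambda+\eps)T,\qquad\PP(d_1<\lambda T/2)\le1/32 .
\]

\textbf{Step 1: the diffusion is usually in $[-L,L]$.} Let $x_j=X^x_{t-t_j}$, where $x=\pm\rho$. Lemma~\ref{lem:ch} on $[t_{j-1},t_j]$, with $\tilde f=0$, gives
\[
\Av{e^{\alpha_0h(t_{j-1},x_{j-1})}\bigm|x_j}\le e^{\alpha_0(h(t_j,x_j)-k_j(x_j))}.
\]
The same inequality holds on the end intervals $[0,t_0]$ and $[t_n,t]$. Let $m',m''$ be the analogues of $m_j$ for these two intervals. The Markov property gives
\begin{equation}\label{eq:prod}
\Bigl\langle\exp\Bigl(\alpha_0\sum_{j=1}^nk_j(x_j)\Bigr)\Bigr\rangle\le\exp\bigl(\alpha_0[h(t,x)+\eps t-m'-m'']\bigr).
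\end{equation}
By Lemma~\ref{lem:growth}, \eqref{eq:conc} and Hoeffding's inequality, it is likely that
\[
h(t,\pm\rho)\le-(\lambda-2\eps)t,\quad m'+m''\ge-\eps t,\quad\sum_jm_j\ge-(\lambda+2\eps)t,\quad\#\{j:d_j<\lambda T/2\}\le n/16 .
\]
On this event, if $|x_j|>L$ for at least $n/8$ indices, then $\sum k_j(x_j)\ge\sum m_j+\lambda nT/32$. So \eqref{eq:prod} yields
\begin{equation}\label{eq:occ}
\Pq\bigl(\#\{1\le j\le n:|x_j|>L\}\ge n/8\bigr)\le e^{\alpha_0(6\eps-\lambda/64)t}=e^{-ct}.
\end{equation}
This is uniform in $s$. By Fubini's theorem, it is likely that \eqref{eq:occ} holds for both starting points, for a set of $s\in[1,2]$ of measure at least $3/4$.

\textbf{Step 2: the drift is usually moderate there.} Let $I'=[-L-1,L+1]$. It is likely that $\inf h(t,\cdot)\ge-2\lambda t$. Using \eqref{eq:chi} with $\chi=1$ on $I'$, it is therefore likely that $\int_0^t\!\int_{I'}u^2\le C_1t$. Put
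\[
E_j=\int_0^1r^{-1/2}\|u(t_j-r)\|_{L^2(I')}^2\,dr .
\]
Then $\int_1^2\sum_jE_j\,ds\le2C_1t$. Hence we can choose $s$, depending on the noise, such that \eqref{eq:occ} holds and $\sum_jE_j\le8C_1t$. For this $s$, at most $n/8$ indices have $E_j>128C_1T$.

\textbf{Step 3: meeting.} Suppose that both diffusions are in $[-L,L]$ at time $t_j$. Let $\mathcal E$ be the event that, during the next unit of backward time, they stay in $I'$ and meet. For the pair without drift, with law $\Pq_0$, we have $\Pq_0(\mathcal E)\ge p_0>0$. Let $e^{M-[M]/2}$ be the Girsanov density for the drift $-F'(u)\mathbf 1_{I'}$. The heat kernel bound gives $\av{[M]}_0\le CE_j$. Jensen's inequality, applied conditionally on $\mathcal E$, now gives
\[
\Pq(\mathcal E)=\Av{\mathbf 1_{\mathcal E}e^{M-[M]/2}}_0\ge p_0\exp\bigl(-\av{|M|+[M]/2}_0/p_0\bigr)\ge p_0e^{-C(1+E_j)} .
\]
So each index $j$ with $E_j\le128C_1T$ and both paths in $[-L,L]$ offers a conditional probability at least $p>0$ of meeting. Outside the two events in \eqref{eq:occ}, there are at least $n/2$ such indices. It is therefore likely that $\Pi(-\rho,\rho)\le2e^{-ct}+(1-p)^{n/2}$.
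\end{proof}

\section{Estimates for a homogeneous force}\label{sec:hom}

Assume \eqref{H1} and \eqref{H3}. Let $N$ be large. In this section we replace $\xi$ by the $N$-periodic extension of its restriction to $[-N/2,N/2)$. Section~\ref{sec:comp} then applies with $\sigma(x)=\phi^N(x-\cdot)\in L^2(\R/N\Z)$, where $\phi^N$ and $R^N$ are the periodizations of $\phi$ and $R$. We still solve the equation on $\R$, and initial data need not be periodic. \emph{All times lie in $[0,N^{1/4}]$.}

A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability, uniformly in the parameters. This property survives intersections of polynomially many events. Put
\[
\ell=(\log N)^{0.51},\qquad \Lambda=\exp\bigl((\log N)^{0.95}\bigr)=N^{o(1)} .
\]
Standard bounds for Gaussian suprema show that w.o.p.
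\begin{equation}\label{eq:noise}
|\partial_x^j(W(t,x)-W(s,x))|\le\ell\qquad\text{for all }x,\ \ |t-s|\le1,\ \ 0\le j\le4 .
\end{equation}
Write
\[
h^\theta(t,x)=\theta x-\Gamma_t(\theta)+\zeta^\theta(t,x),\qquad \Gamma_t(\theta)=-\EE h^\theta(t,0)=\int_0^t\EE F(u^\theta(s,0))\,ds .
\]
The field $\zeta^\theta(t,\cdot)$ is periodic, stationary and centered. The velocity $u^\theta$ is nondecreasing in $\theta$ and has mean $\theta$. It\^o's formula on the circle gives
\begin{equation}\label{eq:mom}
\|u^\theta(t,x)\|_p\le C_p(|\theta|+\sqrt t).
\end{equation}
When $t$ is fixed we omit it from the notation.

\subsection{Curvature and trapping}

\begin{lemma}\label{lem:curv}
The function $\Gamma_t(\theta)-c_0t\theta^2/2$ is convex. If $F(u)=u^2/2$, it is constant for $c_0=1$.
\end{lemma}

\begin{proof}
The function $F_a(p)=F(p)+ap+a^2/2c_0$ is jointly convex in $(p,a)$. Let $h^{\theta,a}$ solve \eqref{eq:hj} with flux $F_a$ and data $\theta y$. A convex combination of such solutions is a subsolution for the averaged parameters. By comparison, $h^{\theta,a}(t,0)$ is concave in $(\theta,a)$.

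The function $h^{\theta,a}(t,x+at)+a^2t/2c_0$ solves \eqref{eq:hj} with flux $F$ and noise $\dot W(t,x+at)$. This noise has the same law as $\dot W$. Therefore
\[
-\EE h^{\theta,a}(t,0)=\Gamma_t(\theta)+\theta at+a^2t/2c_0 .
\]
Restrict this convex function to the line $a=-c_0\theta$. For the Burgers flux, $F_{-\theta}(p)=(p-\theta)^2/2$, so $h^{\theta,-\theta}(t,0)=h^0(t,0)$.
\end{proof}

Let $\Gamma'$ be the right derivative of $\Gamma$, and let $Y^{\theta,x}$ be the endpoint of the backward diffusion of $h^\theta$. Apply Lemma~\ref{lem:ch} with $\tilde h=h^{\theta\mp\eta}$, where $\eta>0$, and use the convexity of $\Gamma$. We obtain
\begin{equation}\label{eq:tail}
\Av{\exp\bigl(\pm\alpha_0\eta\,[Y^{\theta,x}-x+\Gamma'(\theta\mp\eta)]\bigr)}\le\exp\bigl(\alpha_0[\zeta^\theta(x)-\zeta^{\theta\mp\eta}(x)]\bigr).
\end{equation}

The next lemma holds for each realization of the noise.

\begin{lemma}\label{lem:trap}
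Let $p\in\R$, $\eta>0$, $J,Q\ge0$ and $x\le x'\le x+1$. Suppose that $|\zeta^{p+j\eta}|\le Q$ at $x$ and $x'$ for $j=1,2,3,4$, and that
\begin{equation}\label{eq:gap}
\eta\bigl[\Gamma'(p+3\eta)-\Gamma'(p+2\eta)\bigr]\ge\eta+4Q+J+2\ell^2 .
\end{equation}
Let $f$ be Lipschitz, with $f(y')-f(y)\le p(y'-y)+J$ for all $y\le y'$. Then
\[
Sf(x')-Sf(x)\le h^{p+4\eta}(x')-h^{p+4\eta}(x)+Ce^{-\alpha_0\ell^2}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: the two diffusions end on opposite sides of a point.} Put
\[
y_*=x'-\Gamma'(p+3\eta)+\frac{2Q+\ell^2}\eta,\qquad y_1=x-\Gamma'(p+2\eta)-\frac{2Q}\eta,\qquad k(y)=\eta(y_1-y)_+ .
\]
By \eqref{eq:gap}, $k(y_*)\ge J+\ell^2$. By \eqref{eq:tail} and the inequality $z_+\le e^z$,
\begin{equation}\label{eq:right}
\Pq(Y^{p+4\eta,x'}>y_*)\le e^{-\alpha_0\ell^2},\qquad \av{k(Y^{p+\eta,x})}\le1/\alpha_0 .
\end{equation}
Let $\hat f(y)=\inf_{z\le y}[f(z)+p(y-z)]$. Then $f-J\le\hat f\le f$ and $(\hat f-k)'\le p+\eta$. Let $\hat Y$ be the endpoint of the backward diffusion of $S(\hat f-k)$ started from $x$. By \eqref{eq:mono} and the comparison theorem for one-dimensional diffusions, we can couple so that $\hat Y\ge Y^{p+\eta,x}$. As $k$ is nonincreasing, Lemma~\ref{lem:ch} gives, at the point $x$,
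\[
Sf-S(f-k)\le J+S\hat f-S(\hat f-k)\le J+\av{k(\hat Y)}\le J+1/\alpha_0 .
\]
Let $Y$ be the endpoint for $Sf$ started from $x$. Lemma~\ref{lem:ch} with $\tilde f=f-k$ now gives $\av{e^{\alpha_0k(Y)}}\le e^{\alpha_0J+1}$. Hence
\begin{equation}\label{eq:left}
\Pq(Y<y_*)\le e^{1-\alpha_0\ell^2}.
\end{equation}

\textbf{Step 2: the data can be ordered.} Put $\theta=p+4\eta$. Let $f_1=f$ on $[y_*,\infty)$ and $f_1'=f'\wedge\theta$ on $(-\infty,y_*)$. Let $f_2(y)=\theta y$ on $(-\infty,y_*]$ and $f_2'=f'\vee\theta$ on $(y_*,\infty)$. Then $f_1\ge f$, $f_2(y)\ge\theta y$ and $f_1'\le f_2'$. By Lemma~\ref{lem:ch} and \eqref{eq:left},
\[
Sf_1(x)-Sf(x)\le-\alpha_0^{-1}\log\Pq(Y\ge y_*)\le Ce^{-\alpha_0\ell^2}.
\]
In the same way, \eqref{eq:right} gives $Sf_2(x')-h^\theta(x')\le Ce^{-\alpha_0\ell^2}$. By \eqref{eq:mono} we have $Sf\le Sf_1$, $h^\theta\le Sf_2$ and $Sf_1(x')-Sf_1(x)\le Sf_2(x')-Sf_2(x)$. These five inequalities give the claim.
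\end{proof}

The reflection $x\mapsto-x$ replaces $F(u)$ by $F(-u)$ and preserves \eqref{H1} and \eqref{H3}. So each upper bound on increments below has a matching lower bound.

\subsection{Integration by parts}

Fix $\theta$ and $t$. For two independent backward diffusions of $h^\theta$, define
\[
A(z,x)=-\int_0^t\Av{(R^N)'(X^x_r-X^z_r)}\,dr .
\]
This function is antisymmetric and periodic in each variable, and $|A|\le Ct$.

\begin{lemma}\label{lem:ibp}
Let $\Psi$ be a polynomial, $z<x$ and $\Delta=\zeta^\theta(x)-\zeta^\theta(z)$. For all $y$,
\begin{align}
\EE\bigl[\Psi(\zeta^\theta(z))\,(u^\theta(y)-\theta)\bigr]&=-\EE\bigl[\Psi'(\zeta^\theta(z))\,A(z,y)\bigr],\label{eq:ibp1}\\
\EE[\Psi(\Delta)\Delta]&=\EE\Bigl[\Psi'(\Delta)\int_z^x\bigl(A(z,w)+A(w,x)\bigr)\,dw\Bigr].\label{eq:ibp2}
\end{align}
\end{lemma}

\begin{proof}
Let $\Phi\in\mathbb D^{1,2}$ have Wiener chaos kernels $\varphi_n$. The kernels $k_n^y$ of $\zeta^\theta(y)$ are obtained from those of $\zeta^\theta(0)$ by translating all $n$ space variables by $y$. Let $\partial_1$ be the derivative in the first space variable, and let $\partial$ be the derivative in the space variable of the Malliavin derivative. By symmetry of the kernels,
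\[
\frac{d}{dy}\EE[\Phi\zeta^\theta(y)]=\frac d{dy}\sum_nn!\,(\varphi_n,k_n^y)=-\sum_nn\cdot n!\,(\varphi_n,\partial_1k_n^y)=-\EE\bigl(D\Phi,\partial D\zeta^\theta(y)\bigr).
\]
By \eqref{eq:D}, $\partial D\zeta^\theta(y)$ is bounded. So the differentiated series converges uniformly in $y$, by the Cauchy--Schwarz inequality. The left side equals $\EE[\Phi\,(u^\theta(y)-\theta)]$. Formula \eqref{eq:D} also gives $(D\zeta^\theta(z),\partial D\zeta^\theta(y))=A(z,y)$. Taking $\Phi=\Psi(\zeta^\theta(z))$ proves \eqref{eq:ibp1}. Taking $\Phi=\Psi(\Delta)$ and integrating over $y\in[z,x]$ proves \eqref{eq:ibp2}.
\end{proof}

With $\Psi(\Delta)=\Delta^{2p-1}$, H\"older's inequality gives, for integers $p\ge1$,
\begin{equation}\label{eq:inc}
\|\zeta^\theta(x)-\zeta^\theta(z)\|_{2p}^2\le4p\,|x-z|\sup_{w,w'}\|A(w,w')\|_p .
\end{equation}
Since $|A|\le Ct$, the increments are sub-Gaussian at the scale $\sqrt{t|x-z|}$. Use chaining on unit intervals, and \eqref{eq:conc} at integer points. We find that for each $\theta$ and $t$, w.o.p.
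\begin{equation}\label{eq:sup}
\sup_x|\zeta^\theta(t,x)|\le\ell\sqrt t .
\end{equation}

\subsection{Velocity estimate}

From now on, $|\theta|\le\Theta$ with $\Theta$ fixed. We will lose a factor that is exponential in the size of the drift, so it matters that the exponent below is less than $1$.

\begin{lemma}\label{lem:vel}
W.o.p., $|u^\theta(t,x)|\le(\log N)^{0.9}$ for all $t\le N^{1/4}$ and all $x$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a bound depending on the time horizon.} Let $|p|\le\ell$ and $T\le N^{1/4}$. Assume \eqref{eq:noise}, and \eqref{eq:sup} for $\zeta^p$ at integer times. Apply the maximum principle to \eqref{eq:k} between integer times. This shows that the oscillation of $h^p(t,x)-px$ in $x$ is at most $Q=C(\ell\sqrt T+\ell^2)$ for all $t\le T$.

Let $V=\ell+\sup_{[0,T]\times\R}|u^p|$. On an interval $[s,s+1]\cap[0,T]$, the function $q=u^p_x-\tilde W_{xx}$ satisfies
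\[
q_t+F'q_x-\nu q_{xx}=-F''\cdot(q+\tilde W_{xx})^2-F'\tilde W_{xxx}+\nu\tilde W_{xxxx}\le-\tfrac12c_0q^2+CV\ell .
\]
So $q\le2/(c_0(t-s))+C\sqrt{V\ell}$, and the first term is absent if $s=0$. This gives the Oleinik-type bound $u^p_x\le K:=C\sqrt{V\ell}$ on $[0,T]$.

If $|u^p-p|=v$ at some point, then $u^p-p$ has one sign and modulus at least $v/2$ on an adjacent interval of length $v/2K$. Thus $v^2\le4KQ$, and therefore
\[
V\le C(\ell+Q^{2/3}\ell^{1/3}).
\]
In particular, w.o.p. $u^p_x\le N$ in all cases, and $|u^p|\le C\ell^{5/3}$ if $T\le C\ell^2$.

\textbf{Step 2: shortening the horizon.} Fix $t$, and put $C_*=1\vee(9/c_0)$ and $T_0=t$. As long as $T_j>4C_*^2\ell^2$, define $T_{j+1}=C_*\ell\sqrt{T_j}\le T_j/2$. The logarithm of $T_j/(C_*\ell)^2$ is halved at each step. So the sequence stops at some index $n\le C\log\log N$. Put $p_j=\theta+4j$ and $H_j=h^{p_j}_{t-T_j}$.

Apply Lemma~\ref{lem:trap} on the interval $[t-T_{j+1},t]$, with $f=H_j(t-T_{j+1},\cdot)$, $p=p_j$ and $\eta=1$. By \eqref{eq:sup}, w.o.p. we may take $J=2\ell\sqrt{T_j}$ and $Q=\ell\sqrt{T_j}$, for all $x$ and $x'$. Condition \eqref{eq:gap} holds by Lemma~\ref{lem:curv}, since $c_0T_{j+1}\ge9\ell\sqrt{T_j}$. Thus each increment of $H_j(t,\cdot)$ over an interval of length at most $1$ exceeds that of $H_{j+1}(t,\cdot)$ by at most a negligible amount.

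Step 1 bounds the gradient of $H_n$ by $C\ell^{5/3}$. Since $H_0=h^\theta$, the average of $u^\theta(t,\cdot)$ over any interval of length $1/N$ is at most $C\ell^{5/3}$. As $u^\theta_x\le N$, we get $u^\theta(t,\cdot)\le C\ell^{5/3}=C(\log N)^{0.85}$. The lower bound follows by reflection. Finally, take a union bound over $t\in N^{-1}\Z$, and use \eqref{eq:gron} between these times.
\end{proof}

Use this lemma and \eqref{eq:mom} with $\Theta+1$ in place of $\Theta$. They give $|\Gamma_t|\le Ct(\log N)^2$ on $[-\Theta-1,\Theta+1]$. By convexity,
\begin{equation}\label{eq:Gp}
|\Gamma_t'(\theta)|\le Ct(\log N)^2,\qquad|\theta|\le\Theta .
\end{equation}

\subsection{Fluctuation estimate}

\begin{lemma}\label{lem:A}
On the event of Lemma~\ref{lem:vel}, $|A|\le\Lambda$ everywhere, and
\begin{equation}\label{eq:Aup}
|A(z,x)|\le\Lambda\,\Pq(Y^x-Y^z<r_0)+e^{-\sqrt N},\qquad r_0\le x-z\le N/2 .
\end{equation}
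If $R'\le0$ on $(0,\infty)$, then also $A(z,x)\ge-e^{-\sqrt N}$ for $0\le x-z\le N/2$, and
\begin{equation}\label{eq:Alow}
A(z,x)\ge\Lambda^{-1}\bigl(1-\Pi(z,x)\bigr)-e^{-\sqrt N},\qquad r_0\le x-z\le N/2 .
\end{equation}
\end{lemma}

\begin{proof}
By periodicity and antisymmetry we may assume $0<x-z\le N/2$. Let $M=C(\log N)^{0.9}\ge1$ bound $|F'(u^\theta)|$. The difference $\delta_r=X^x_r-X^z_r$ has quadratic variation $4\nu r$ and a drift of size at most $2M$. After the meeting time $\tau$ its law is symmetric, while $(R^N)'$ is odd. It reaches $3N/4$ with probability at most $e^{-N}$. Hence, up to an error of at most $e^{-\sqrt N}$,
\[
A(z,x)=-\Bigl\langle\int_0^{\tau\wedge t}R'(\delta_r)\,dr\Bigr\rangle .
\]
Define $\psi$ on $[0,\infty)$ by $\psi(0)=0$ and $\psi'(d)=(e^{M(r_0-d)_+/\nu}-1)/2M$. Then $2\nu\psi''+2M|\psi'|=-\mathbf 1_{(0,r_0)}$. It\^o's formula gives
\[
\Bigl\langle\int_0^{\tau\wedge t}\mathbf 1_{\{\delta_r<r_0\}}\,dr\Bigr\rangle\le\psi(\delta_0)-\av{\psi(\delta_{\tau\wedge t})}\le r_0e^{Mr_0/\nu}\,\Pq(\delta_{\tau\wedge t}<r_0)
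\]
when $\delta_0\ge r_0$, and the bound $r_0e^{Mr_0/\nu}$ in all cases. By symmetry after $\tau$, we have $\Pq(\tau\le t)\le2\Pq(\delta_t\le0)$. So $\Pq(\delta_{\tau\wedge t}<r_0)\le3\Pq(\delta_t<r_0)$, and the upper bounds follow.

Now let $R'\le0$ on $(0,\infty)$, so that the integrand $-R'(\delta_r)$ is nonnegative. Choose $[d_1,d_2]\subset(0,r_0)$ on which $R'\le-c$. Let $\tilde\psi$ be smooth and nondecreasing, equal to $0$ below $d_1$ and to $1$ above $d_2$. If $\delta_0\ge r_0$, It\^o's formula gives
\[
\Pq(\tau\le t)\le1-\av{\tilde\psi(\delta_{\tau\wedge t})}\le CM\Bigl\langle\int_0^{\tau\wedge t}|R'(\delta_r)|\,dr\Bigr\rangle .
\]
This proves \eqref{eq:Alow}.
\end{proof}

With \eqref{eq:inc}, this gives a diffusive bound that is uniform in $t\le N^{1/4}$:
\begin{equation}\label{eq:brown}
\|\zeta^\theta(t,x)-\zeta^\theta(t,z)\|_p\le C_p\sqrt{\Lambda|x-z|}.
\end{equation}
For the rest of this section, $N^{1/5}\le t\le N^{1/4}$. Put
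\[
\omega(\theta,\eta)=\Gamma_t'(\theta+\eta)-\Gamma_t'(\theta-\eta)\ge2c_0t\eta .
\]

\begin{proposition}\label{prop:fluc}
For every $\eps>0$ and $p<\infty$,
\[
\|\zeta^\theta(t,0)\|_p\le C_{\eps,p}\,t^\eps\,\omega(\theta,t^{-1/3+\eps})^{1/2}.
\]
\end{proposition}

\begin{proof}
Fix an integer $p\ge1$, and put $q(\theta)=\|\zeta^\theta(0)\|_{2p}$. Let $\bar\zeta$ be the average of $\zeta^\theta$ over a period. Then
\[
\zeta^\theta(0)-\bar\zeta=-\int_{-N/2}^{N/2}\Bigl(\frac{\sgn y}2-\frac yN\Bigr)(u^\theta(y)-\theta)\,dy .
\]
Multiply by $\zeta^\theta(0)^{2p-1}$, and use \eqref{eq:ibp1} and H\"older's inequality. This gives
\begin{equation}\label{eq:q1}
q(\theta)^2\le C\int_{-N/2}^{N/2}\|A(0,y)\|_p\,dy+C\|\bar\zeta\|_{2p}^2 .
\end{equation}
By \eqref{eq:D}, $|D\bar\zeta|^2$ is the average of $\int_0^t\av{R^N(X^x_r-X^z_r)}\,dr$ over $x$ and $z$. On the event of Lemma~\ref{lem:vel}, the diffusions move by at most $\sqrt N$, except with negligible probability. So w.o.p. $|D\bar\zeta|^2\le CtN^{-1/2}$. Since always $|D\bar\zeta|^2\le Ct$, inequality \eqref{eq:poin} gives $\|\bar\zeta\|_{2p}\le C$.

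Let $\pi(r)=\Pq(|Y^{\theta,0}+\Gamma'(\theta)|\ge r)$. Suppose $y\ge r_0$ and $Y^{\theta,y}-Y^{\theta,0}<r_0$. Then one of $Y^{\theta,0}+\Gamma'(\theta)$ and $Y^{\theta,y}-y+\Gamma'(\theta)$ has modulus at least $(y-r_0)/2$. By Lemma~\ref{lem:A} and stationarity, \eqref{eq:q1} becomes
\[
q(\theta)^2\le C\Lambda\Bigl(1+\int_0^\infty\|\pi(r)\|_p\,dr\Bigr).
\]
Put $\eta=t^{-1/3}$ and $Z=|\zeta^{\theta-\eta}(0)|+|\zeta^\theta(0)|+|\zeta^{\theta+\eta}(0)|$. By \eqref{eq:tail}, $\pi(\omega(\theta,\eta)+r)\le2e^{\alpha_0(Z-\eta r)}$. Splitting according to whether $Z>\eta r/2$, we get
\[
\|\pi(\omega(\theta,\eta)+r)\|_p\le\min\bigl\{1,(2\|Z\|_{2p}/\eta r)^2\bigr\}+2e^{-\alpha_0\eta r/2}.
\]
Integrating in $r$ yields
\begin{equation}\label{eq:q2}
q(\theta)^2\le C\Lambda\Bigl(\omega(\theta,\eta)+\eta^{-1}\bigl(1+\max_{|i|\le1}q(\theta+i\eta)\bigr)\Bigr).
\end{equation}

Fix $n$ with $2^{-n}<\eps$, and let $\omega_*=\omega(\theta,(n+1)\eta)$. Our choice of $\eta$ gives $\eta^{-1}\le C\sqrt{\omega_*}$. Put $y_j=1+\max_{|i|\le j}q(\theta+i\eta)/\sqrt{\omega_*}$. Applying \eqref{eq:q2} at the slopes $\theta+i\eta$ gives $y_j^2\le C\Lambda y_{j+1}$ for $j\le n$. By \eqref{eq:conc}, $y_{n+1}\le C\sqrt t$. Hence $y_0\le C\Lambda t^{2^{-n-2}}\le Ct^\eps$. Finally, $(n+1)\eta\le t^{-1/3+\eps}$ for large $N$.
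\end{proof}

\subsection{Trapping at the scale \texorpdfstring{$t^{-1/3}$}{t\^{}(-1/3)}}

Fix $\eps\in(0,1/10)$ and put $\eta=t^{-1/3+\eps}$. Let $\mathcal C$ be the set of Lipschitz functions $f$ such that
\[
|f(y')-f(y)-\theta(y'-y)|\le t^{1/3}+\eta|y'-y|\qquad\text{for all }y,y' .
\]

\begin{proposition}\label{prop:trap}
There are deterministic slopes $\theta^-\le\theta\le\theta^+$, with $\theta^+-\theta^-\le C_\eps\eta$, that have the following property. For each $x\le x'\le x+1$, w.o.p., simultaneously for all $f\in\mathcal C$,
\[
\int_x^{x'}u^{\theta^-}(t)-Ce^{-\alpha_0\ell^2}\le Sf(x')-Sf(x)\le\int_x^{x'}u^{\theta^+}(t)+Ce^{-\alpha_0\ell^2}.
\]
\end{proposition}

\begin{proof}
We have no pointwise upper bound on the curvature of $\Gamma$. So we first look for a slope near which the curvature does not vary too fast. Let $n=\lceil2/\eps\rceil$ and
\[
\omega_j=\Gamma'(\theta+(j+1)\eta)-\Gamma'(\theta+j\eta).
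\]
By Lemma~\ref{lem:curv} and \eqref{eq:Gp}, $c_0t\eta\le\omega_j\le t^2$ for $0\le j\le4n+5$. Start from $j=2n+3$. Whenever there is an index $i$ with $|i-j|\le2$ and $\omega_i>t^\eps\omega_j$, move to it. After at most $n$ moves we reach an index $3\le j\le4n+3$ such that $\omega_i\le t^\eps\omega_j$ for all $|i-j|\le2$.

Put $p=\theta+(j-2)\eta\ge\theta+\eta$ and $\theta^+=p+4\eta$. Every $f\in\mathcal C$ satisfies the hypothesis of Lemma~\ref{lem:trap} with $J=t^{1/3}$. For $i=1,\dots,4$ we have $\omega(p+i\eta,\eta)\le2t^\eps\omega_j$. Apply Proposition~\ref{prop:fluc} with $\eps/4$ and arbitrarily high moments. It shows that w.o.p. we may take $Q=t^\eps\sqrt{\omega_j}$.

The left side of \eqref{eq:gap} equals $\eta\omega_j$. It satisfies both
\[
\eta\omega_j\ge\sqrt{c_0}\,t^{3\eps/2}\sqrt{\omega_j}\qquad\text{and}\qquad\eta\omega_j\ge c_0t^{1/3+2\eps}.
\]
So \eqref{eq:gap} holds for large $N$, and Lemma~\ref{lem:trap} gives the upper bound. The lower bound follows by reflection.
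\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Exponential mixing}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Let $f$ be Lipschitz with $f'\in L^1$. Lemma~\ref{lem:sync} and Proposition~\ref{prop:meet} give
\begin{equation}\label{eq:two}
\EE\|(S_{s,t}f)'-u^0_s(t)\|_{L^1(-\rho,\rho)}\le\|f'\|_{L^1}\Bigl(C_\rho e^{-c(t-s)}+\mathbf 1_{\{\|f\|_{L^\infty}>\eps(t-s)\}}\Bigr).
\end{equation}
For $s-1\le s'\le s$, take $f=h^0_{s'}(s,\cdot)$, which is independent of the noise after time $s$. Its supremum norm has Gaussian tails by \eqref{eq:conc}, and \eqref{eq:L1} controls $\|f'\|_{L^1}$. Hence
\[
\EE\|u^0_{s'}(t)-u^0_s(t)\|_{L^1(-\rho,\rho)}\le C_\rho e^{-c(t-s)}.
\]
Summing over unit steps, we see that $U(t)=\lim_{s\to-\infty}u^0_s(t)$ exists, and that $\EE\|U(t)-u^0(t)\|_{L^1(-\rho,\rho)}\le C_\rho e^{-ct}$. The process $U$ is adapted and stationary by construction.

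Interpolate the bound for one step with the polynomial $L^4$-bound in \eqref{eq:en}. This shows that the convergence also holds in $L^2(\Omega\times(-\rho,\rho))$, locally uniformly in $t$. We may therefore pass to the limit in the weak form of \eqref{eq:cl}. Finally, \eqref{eq:two} with $f(x)=\int_{-\infty}^xu_0$ gives \eqref{eq:dec} for $t\ge\|u_0\|_{L^1}/\eps$.
\end{proof}

\subsection{Polynomial mixing}

\begin{proof}[Proof of Theorem~\ref{thm:hom}, except for part (b)]
Let $t$ be large and $N=\lceil(2t)^4\rceil$. By Proposition~\ref{prop:line}, we may estimate velocities on $|x|\le N/8$ in the periodic model, at a negligible cost.

\textbf{Step 1: two solutions are close.} Let $u=(Sf)'$, where $f$ may be random. Suppose that w.o.p. $f\in\mathcal C$ and $|u|\le(\log N)^{0.9}$ on $[0,t]\times\R$. Suppose also that each moment of $u(t,0)$ is bounded by a power of $N$.

Use \eqref{eq:noise} and Duhamel's formula on $[t-1,t]$. W.o.p., the $C^{1/2}$-norms of $u(t)$ and $u^{\theta^\pm}(t)$ are at most $C(\log N)^2$. Proposition~\ref{prop:trap} with $x=0$ and $x'=1/N$ then gives, w.o.p.,
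\[
u^{\theta^-}(t,0)-N^{-1/3}\le u(t,0)\le u^{\theta^+}(t,0)+N^{-1/3}.
\]
We also have $u^{\theta^-}\le u^\theta\le u^{\theta^+}$ and $\EE(u^{\theta^+}-u^{\theta^-})=\theta^+-\theta^-$. It follows that, for every $p\ge1$,
\begin{equation}\label{eq:close}
\EE|u(t,0)-u^\theta(t,0)|^p\le C_{\eps,p}(\log t)^{p-1}\,t^{-1/3+\eps}.
\end{equation}

\textbf{Step 2: the stationary solution.} Let $0\le s\le t$ and $f=h^\theta_{-s}(0,\cdot)$. We use Section~\ref{sec:hom} after a shift of time by $s$. Apply \eqref{eq:brown} at integer points, and use Lemma~\ref{lem:vel} and periodicity. For each $\delta>0$, w.o.p.
\[
|f(y')-f(y)-\theta(y'-y)|\le N^\delta(1+|y'-y|^{1/2})\le N^\delta+N^{2\delta}/\eta+\eta|y'-y|
\]
for all $y,y'$. If $\delta$ is small in terms of $\eps$, this puts $f$ in $\mathcal C$. The other hypotheses of Step 1 follow from Lemma~\ref{lem:vel} and \eqref{eq:mom}. So \eqref{eq:close} holds for $u=u^\theta_{-s}$.

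Now return to the line, and sum over dyadic time intervals. The limit $U^\theta(t,x)=\lim_{s\to-\infty}u^\theta_s(t,x)$ exists in every $L^p(\PP)$, and
\begin{equation}\label{eq:flat}
\EE|u^\theta(t,x)-U^\theta(t,x)|\le C_\eps t^{-1/3+\eps}.
\end{equation}
The field $U^\theta$ is adapted and space-time stationary, and has mean $\theta$. It is ergodic under translations, being a translation-covariant function of white noise. Passing to the limit in Duhamel's formula shows that it solves \eqref{eq:cl}, and that its local H\"older norms have all moments. By the Borel--Cantelli lemma, it belongs to the class of Proposition~\ref{prop:line}. Hence $\mu_\theta$ is invariant.

\textbf{Step 3: general data.} If $u_0$ satisfies \eqref{eq:data}, its primitive belongs to $\mathcal C$ for large $t$. Moreover, $u^{-K}\le u\le u^K$. So Step 1 applies, and with \eqref{eq:flat} it gives \eqref{eq:hom} at $x=0$. Condition \eqref{eq:data} is translation invariant, so the bound holds at every $x$.

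\textbf{Step 4: uniqueness.} Let $u_0\in\mathcal X$ be stationary, ergodic, integrable with mean $\theta$, and independent of the future noise. Let $v_n$ be its truncation at the levels $\pm n$, and put
\[
u_0^n(x)=\theta+v_n(x)-\frac1n\int_x^{x+n}v_n .
\]
Then $u_0^n$ satisfies \eqref{eq:data} with a deterministic constant. By the ergodic theorem, $\EE|u_0^n(0)-u_0(0)|\to0$. Part (a) and the contraction \eqref{eq:contr} now show that $\EE|u(t,x)-U^\theta(t,x)|\to0$. If the law of $u_0$ is invariant, it must therefore be $\mu_\theta$.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem~\ref{thm:hom}(b)]
We show that the stationary height keeps fluctuating at distances where the height started from flat data no longer does. As before, $N=\lceil(2t)^4\rceil$.

\textbf{Step 1: nearby diffusions meet.} Use Proposition~\ref{prop:trap} with $\eps=1/20$, and let $r_0\le y\le t^{1/4}$. Let $k$ be Lipschitz with $|k|\le1$, and let $0<a\le1$. Both $\theta z$ and $\theta z+ak(z)$ belong to $\mathcal C$. So w.o.p., simultaneously for all $k$ and $a$, the increments over $[0,y]$ of the two corresponding solutions differ by at most
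\[
G=\int_0^y(u^{\theta^+}-u^{\theta^-})(t)+N^{-1}.
\]
By \eqref{eq:lin}, $|\av{k(Y^{\theta,y})}-\av{k(Y^{\theta,0})}|\le G/a+Ca$. Take $a=1\wedge\sqrt G$ and use \eqref{eq:tv}. This gives $\Pi(0,y)\le C\sqrt G$ w.o.p. Since $\EE G\le Ct^{1/4-1/3+1/20}\to0$, we get $\EE\Pi(0,y)\to0$. By \eqref{eq:Alow}, $\EE A(0,y)\ge1/(2\Lambda)$.

\textbf{Step 2: the stationary height is rough.} Given a large $x$, take $t=x^4$ and $\Delta=\zeta^\theta(t,x)-\zeta^\theta(t,0)$. By \eqref{eq:ibp2}, Lemma~\ref{lem:A} and Step 1,
\[
\EE\Delta^2=2\int_0^x\EE A(0,y)\,dy\ge\frac x{2\Lambda}.
\]
Together with \eqref{eq:brown}, this gives $\|\Delta\|_1\ge\|\Delta\|_2^3/\|\Delta\|_4^2\ge c\Lambda^{-5/2}\sqrt x$. By \eqref{eq:flat} and Proposition~\ref{prop:line}, replacing $u^\theta(t)$ by $U^\theta(t)$ changes $\Delta$ by $o(1)$ in $L^1(\PP)$. Hence, for every $\theta$, every $\eps>0$ and all large $x$,
\begin{equation}\label{eq:rough}
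\EE\Bigl|\int_0^x\bigl(U^\theta(0,y)-\theta\bigr)\,dy\Bigr|\ge x^{1/2-\eps}.
\end{equation}

\textbf{Step 3: comparison.} Fix $\eps\in(0,1/20)$ and put $\eta=t^{-1/3+\eps}$. By \eqref{eq:Gp},
\[
\int_{-\Theta}^\Theta\omega(\theta,\eta)\,d\theta\le C\eta t(\log t)^2 .
\]
Markov's inequality and the Borel--Cantelli lemma show that, for almost every $\theta$, we have $\omega(\theta,\eta)\le t^{2/3+2\eps}$ for all large $t$ of the form $2^n$. For the Burgers flux this holds for every $\theta$, by Lemma~\ref{lem:curv}.

For such $\theta$ and $t$, Proposition~\ref{prop:fluc} gives $\|\zeta^\theta(t,0)\|_1\le Ct^{1/3+2\eps}$. Take $x=t^{2/3+6\eps}$. By stationarity, \eqref{eq:rough} and Proposition~\ref{prop:line}, on the line we have
\[
x\,\EE|u^\theta(t,0)-U^\theta(t,0)|\ge x^{1/2-\eps}-Ct^{1/3+2\eps}\ge\tfrac12x^{1/2-\eps}.
\]
Thus $\EE|u^\theta(t,0)-U^\theta(t,0)|\ge ct^{-1/3-4\eps}$ for large dyadic $t$. By \eqref{eq:contr} the left side is nonincreasing in $t$, so the bound holds for all large $t$. Let $\eps\to0$ along a sequence, and combine this with part (a).
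\end{proof}

\appendix
\section{Auxiliary results}

\subsection{Gaussian inequalities}

Let $\Phi$ be a measurable function of the noise that is $K$-Lipschitz along Cameron--Martin directions. Then $\Phi$ belongs to every Sobolev space $\mathbb D^{1,p}$, its Malliavin derivative agrees with its directional derivatives, and
\begin{align}
\PP(|\Phi-\EE\Phi|>r)&\le2e^{-r^2/2K^2},\label{eq:conc}\\
\|\Phi-\EE\Phi\|_p&\le C_p\bigl\||D\Phi|\bigr\|_p,\qquad 2\le p<\infty .\label{eq:poin}
\end{align}
See \cite[Chapters 4 and 5]{Bog98} and \cite[Chapter 2]{Pis86}.

\subsection{From periodic noise to the line}

\begin{proposition}\label{prop:line}
Assume \eqref{H1} and \eqref{H3}. For each $u_0\in\mathcal X$, equation \eqref{eq:cl} has a unique continuous solution that is $O(|x|^\delta)$ for every $\delta>0$, locally uniformly in time.

If $u_0$ is bounded and $u^N$ is the solution with $N$-periodic noise, then $\|u(t,x)-u^N(t,x)\|_p$ is negligible for each $p$, uniformly in $t\le N^{1/4}$ and $|x|\le N/8$.

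If two solutions are jointly stationary in $x$, then
\begin{equation}\label{eq:contr}
\EE|u(t,0)-\tilde u(t,0)|\le\EE|u(s,0)-\tilde u(s,0)|,\qquad s\le t .
\end{equation}
\end{proposition}

\begin{proof}
The difference $w$ of two solutions satisfies $w_t+(\mathfrak bw)_x=\nu w_{xx}$ wherever their noises agree, with $|\mathfrak b|\le C(1+|u|+|\tilde u|)$. Thus, for a weight $\varphi\ge0$ supported in that region,
\begin{equation}\label{eq:w}
\frac d{dt}\int|w|\varphi\le\int|w|\bigl(|\mathfrak b||\varphi'|+\nu|\varphi''|\bigr).
\end{equation}
Suppose that, for $|x|\le N/4$ and $t\le T\le N^{1/4}$, the data and the noises agree and both solutions are bounded by $\sqrt N$. Let $|x_0|\le N/6$. Take $\varphi=1/\cosh(x-x_0)$, cut off near $\pm N/4$. Gronwall's inequality bounds $\int|w|\varphi$ by $e^{CN^{3/4}-cN}$. Interior parabolic estimates cost only a power of $N$, so
\begin{equation}\label{eq:local}
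|w|\le e^{-\sqrt N}\qquad\text{on }[0,T]\times[-N/8,N/8].
\end{equation}
Letting $N\to\infty$ proves uniqueness.

For existence, solve with $N$-periodic noise and with $u_0$ extended by constants outside $[-N,N]$. Fix $T$. By \eqref{eq:gron}, \eqref{eq:noise} and the Borel--Cantelli lemma, these solutions are bounded by $N^{o(1)}$ on $[0,T]$ along dyadic $N$. The $N$-periodic and $2N$-periodic noises agree on $[-N/4,N/4]$. So \eqref{eq:local} shows that the solutions converge to a solution with the required growth.

If $|u_0|\le K$, then $u^N$ lies between the periodic solutions with data $\pm K$. By Lemma~\ref{lem:vel}, w.o.p. \eqref{eq:local} applies with $T=N^{1/4}$ to all the pairs $(u^{2^jN},u^{2^{j+1}N})$, $j\ge0$. Summing over $j$ shows that $u-u^N$ is negligible w.o.p. By \eqref{eq:mom} and Fatou's lemma, both solutions have polynomially bounded moments. This gives the statement in $L^p(\PP)$.

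Finally, take $\varphi=(1+x^2/L^2)^{-1}$ in \eqref{eq:w}. Since $|\mathfrak b|\le C(1+|x|)^{1/2}$ with a random constant $C$, we get
\[
\int|w(t)|\varphi\le e^{C(t-s)/\sqrt L}\int|w(s)|\varphi .
\]
Divide by $\int\varphi$, let $L\to\infty$ using the ergodic theorem, and take expectations. This proves \eqref{eq:contr}.
\end{proof}

\end{document}
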